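\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{ques}[lemma]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\emb}{\hookrightarrow}

\begin{document}
\title{Asymptotic Inequivalence of Higher Symplectic Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first Ekeland--Hofer capacity of a centrally symmetric convex body is equivalent to its cylindrical capacity. We show that no such statement holds for higher capacities. Two capacities that equal the $k$-th Ekeland--Hofer capacity on ellipsoids can differ by a factor of order $k/\log^4 k$ on the unit ball of a complex norm, where $k$ is the trivial upper bound. We also construct doubly exponentially many convex bodies in $\R^{2n}$, none of which embeds symplectically into a large dilate of another. Their number is essentially optimal for area factors up to $n^{1/3-o(1)}$. Some of these bodies lie at polynomial symplectic distance from all ellipsoids and all convex toric domains.
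\end{abstract}

\section{Introduction}

Identify the standard symplectic space $\R^{2n}$ with $\C^n$. For convex bodies $K$ and $L$, write $K\emb L$ if the interior of $K$ embeds symplectically into $L$. The main obstructions to such embeddings are symplectic capacities, which are usually calibrated on the ellipsoids
$$E(a_1,\dots,a_n)=\Bigl\{z\in\C^n \,:\, \sum \pi|z_i|^2/a_i\le 1\Bigr\}.$$

\begin{definition}
A capacity is a positive function $c$ on the convex bodies in $\C^n$ such that

\noindent $(P1)$ \, $c(K)\le c(L)$ whenever $K\emb L$,

\noindent $(P2)$ \, $c(rK)=r^2c(K)$ for $r>0$.

\noindent It is called $k$-normalized if, in addition,

\noindent $(P3)$ \, $c(E(a_1,\dots,a_n))$ is the $k$-th smallest of the numbers $ja_i$, $j\in{\mathbb N}$, counted with repetitions.
\end{definition}

The basic example is the $k$-th spectral invariant $c_k$ of Ekeland and Hofer~\cite{EH0}, recalled in Section~\ref{sec-cap}. By~\cite{Mat,GR2}, it agrees with the $k$-th Ekeland--Hofer and Gutt--Hutchings capacities~\cite{EH2,GH}. Every $k$-normalized capacity lies between
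$$\underline c_k(K)=\sup\{c_k(E): E\emb K\}\quad{\rm and}\quad \overline c_k(K)=\inf\{c_k(E): K\emb E\},$$
where $E$ runs over ellipsoids. For $k=1$ these are the Gromov width and the cylindrical capacity.

The conjecture that $\underline c_1=\overline c_1$ on convex bodies was disproved by Haim-Kislev and Ostrover~\cite{HKO}. Its asymptotic version asks only for equality up to a factor independent of the dimension. In this direction, Gluskin and Ostrover~\cite{GO} proved that $\overline c_1\le 4c_1$ on centrally symmetric bodies, and the equality $\underline c_1=\overline c_1$ was recently obtained for Lagrangian products of symmetric bodies~\cite{OA,TZ}. For general $k$, Abbondandolo and Hutchings asked on which domains the values of a capacity on ellipsoids determine it (see~\cite{GR1}). All $n$-normalized capacities coincide near the ball~\cite{ABE}, but they do not coincide on the polydisc when $n\ge3$~\cite{GR1}. This leaves the asymptotic problem.

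\begin{ques}\label{ques}
Are $\underline c_k$, $c_k$ and $\overline c_k$ equivalent on centrally symmetric convex bodies, up to a constant independent of $k$ and $n$? More strongly, can every such body be symplectically squeezed between two homothetic ellipsoids whose ratio is an absolute constant?
\end{ques}

Our first result answers this in the negative. A convex body is called circular if $e^{i\theta}K=K$ for all $\theta$, that is, if it is the unit ball of a complex norm. Throughout, $C$ denotes a sufficiently large absolute constant, which may change from one occurrence to the next.

\begin{theorem}\label{thm-k}
For $k\ge2$ and $n\ge Ck^3$ there are circular convex bodies $K,K'\subset\C^n$ with
$$\overline c_k(K)\ge \frac{k}{C\log^4k}\;c_k(K),\qquad c_k(K')\ge \frac{k}{C\log^4k}\;\underline c_k(K').$$
\end{theorem}

\begin{remark}\label{rem-k1}{\rm
A circular body of inradius $r$ lies in a unitary image of the cylinder of radius $r$. All its $k$-normalized capacities therefore belong to $[\pi r^2,k\pi r^2]$, and only the logarithm in Theorem~\ref{thm-k} can be improved. For the same reason our examples say nothing about $k=1$. We do not settle the question in~\cite{GO} of whether $\overline c_1\le C\underline c_1$ for all convex bodies.}
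\end{remark}

The same construction yields a much stronger statement. Up to constants depending on $n$, Guth's theorem~\cite{Gu}, combined with John's, says that the Gromov width and the volume decide all embeddings between convex bodies. When the allowed loss is a small power of $n$, the embedding problem turns out to contain every partial order of nearly exponential size.

\begin{theorem}\label{main-thm}
Let $2\le\Lambda\le n^{1/3}/(C\log^3n)$ and $N=\lfloor\exp\bigl(n/(C\Lambda\log^2\Lambda)\bigr)\rfloor$. There are circular convex bodies $B(1)\subset K_S\subset B(n)$ in $\C^n$, indexed by the subsets $S\subset\{1,\dots,N\}$ and with volumes within a factor $2$ of each other, such that
$$S\subset S'\ \Longrightarrow\ K_S\subset K_{S'},\qquad\quad S\not\subset S'\ \Longrightarrow\ K_S\not\emb\sqrt\Lambda\,K_{S'}.$$
\end{theorem}

Here $B(r)$ is the ball of radius $r$. Call $K$ and $L$ \emph{$\Lambda$-incomparable} if $K\not\emb\sqrt\Lambda L$ and $L\not\emb\sqrt\Lambda K$. Let ${\cal N}(n,\Lambda)$ be the largest number of pairwise $\Lambda$-incomparable centrally symmetric convex bodies lying between $B(1)$ and $B(n)$.

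\begin{corollary}\label{cor}
Let $C\le\Lambda\le n^{1/3}/(C\log^3n)$.

\noindent {\rm (i)} There is a circular convex body $K\subset\C^n$ such that no convex toric domain $X$, and in particular no ellipsoid or polydisc, satisfies $X\emb K\emb\sqrt\Lambda X$.

\noindent {\rm (ii)} One has
$$\frac{n}{C\Lambda\log^2\Lambda}\le\log\log{\cal N}(n,\Lambda)\le\frac{Cn\log\Lambda}{\Lambda}.$$

\noindent {\rm (iii)} Suppose that a family of capacities has the following property: if $c(K)\le c(L)$ for all its members $c$, with $K$ and $L$ circular, then $K\emb\sqrt\Lambda L$. Then the family has at least $\lfloor\exp(n/(C\Lambda\log^2\Lambda))\rfloor$ members.
\end{corollary}

The upper bound in (ii) is proved using inclusions only. In this sense, arbitrary symplectic embeddings identify hardly more convex bodies than inclusions do. Part (ii) is a symplectic counterpart of Pisier's theorem on the metric entropy of the Banach--Mazur compactum~\cite{Pi}, a problem in the tradition of Gluskin's theorem~\cite{Gl}. As for (i), a positive distance from the monotone toric domains was known for the body of~\cite{HKO} (see~\cite{HiZ}). John's theorem gives the upper bound $2n$ for the distance of a symmetric body from the ellipsoids, and we do not know the correct exponent.

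Our obstructions are the spectral invariants with coefficients in $\F_p$, for many primes $p$. Capacities in positive characteristic have been studied by Zhang~\cite{Zh}, by \c{C}ineli, Ginzburg and G\"urel~\cite{CGG}, and by Deutsch~\cite{De}. Deutsch computed them for convex toric domains, and used torsion to find obstructions that the rational capacities miss. What is new here is a construction that makes the dependence on the field as large as possible, for many fields independently.

It is easy to make the $k$-th capacity over $\F_p$ small: intersect cylinders whose directions form a circle bundle with $p$-torsion Euler class. The difficulty is to keep the capacities over the other fields large. By convexity, differences of nearby directions also carry short loops, and normally these fill out a large linear family, which every field detects. We prevent this by placing the directions in Hilbert space so that their inner products decay logarithmically. A short loop must then concentrate on a few small clusters of directions. This step is inspired by the barycenter spaces of Bahri--Coron~\cite{BC} and Djadli--Malchiodi~\cite{DM}, and the clusters are obtained by a version of robust single linkage~\cite{CD}.

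\smallskip
\noindent{\bf Notations:} The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in the first variable. The support function of $K$ is $h_K(w)=\max_{z\in K}{\rm Re}\langle w,z\rangle$, and $g_K$ is its gauge. A convex toric domain is a set $X_\Omega=\{z:(\pi|z_1|^2,\dots,\pi|z_n|^2)\in\Omega\}$, where $\Omega$ is the intersection of $[0,\infty)^n$ with a convex body that is symmetric in each coordinate. Loops are defined on $S^1=\R/\Z$, which acts on them by time shift, and $\hat y(q)$ denotes a Fourier coefficient. On vectors, $S^1$ acts by scalar multiplication.

\section{Capacities with Coefficients in a Field}\label{sec-cap}

Fix a field $\F$. For an $S^1$-space $X$, let $e\in H^2_{S^1}(X;\F)$ be the Euler class in Borel singular cohomology. The Fadell--Rabinowitz index~\cite{FR} is $\ind_\F X=\inf\{k:e^k=0\}$. We use the following standard facts.
\begin{itemize}
\item An equivariant map $X\to X'$ implies $\ind X\le\ind X'$.
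\item The index is subadditive for covers by invariant open sets.
\item If $\ind X\ge k$, then some compact invariant subset has index at least $k$.
\item If $w:X\to X'$ satisfies $w(\zeta x)=\zeta^qw(x)$ and $e=0$ on $X'$, then $qe=0$ on $X$. We say that $w$ has weight $q$.
\end{itemize}
For a loop $y\in H^1(S^1,\C^n)$ put
$$A(y)=\frac12\int{\rm Re}\langle-i\dot y,y\rangle=\pi\sum_q q|\hat y(q)|^2,\qquad \ell_K(y)=\int h_K(-i\dot y),$$
and let ${\cal X}_T(K)$ be the open set of mean zero loops with $\ell_K(y)^2<4TA(y)$.

\begin{definition}
$c_k^\F(K)=\inf\{T>0:\ind_\F{\cal X}_T(K)\ge k\}$, and $c_k=c_k^\Q$.
\end{definition}

Clearly $c_k^\F$ is translation invariant, monotone under inclusion, and satisfies $(P2)$. The customary definition has $\int h_K^2(-i\dot y)$ in place of $\ell_K(y)^2$. It gives the same number, by Cauchy--Schwarz and Step 3 of the next proof.

We shall repeatedly reparametrize loops. Given $\varrho\in L^1(S^1)$, bounded below by a positive constant, define $\sigma$ by $\dot\sigma=\varrho/\int\varrho$ and $\int_0^1(\sigma(t)-t)\,dt=0$, and set $y^\varrho=y\circ\sigma^{-1}$. Shifting $y$ and $\varrho$ in time shifts $y^\varrho$ by the same amount. For $q\ne0$ the coefficient
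$$\widehat{y^\varrho}(q)=\frac1{2\pi iq}\int e^{-2\pi iq\sigma(t)}\dot y(t)\,dt$$
thus has weight $q$, and it is continuous in $(\dot y,\varrho)\in L^1\times L^1$. If the speed of $y$, measured in some gauge, is at most $\varrho$, then that of $y^\varrho$ is at most $\int\varrho$.

\begin{proposition}\label{prop-mono}
If $K\emb L$, then $c_k^\F(K)\le c_k^\F(L)$.
\end{proposition}

This is due to Matijevi\'c~\cite{Mat}, who writes the Floer-theoretic proof over $\Z/2$ and notes that it works over any field. Odd primes are essential for us, so we include a direct proof by the linking method of~\cite{EH1,EH2,Si}.

\begin{proof}[{\bf Proof of Proposition~\ref{prop-mono}}]
Let $T'>T>c_k^\F(L)$. We show that $\ind{\cal X}_{T'}(K)\ge k$. By approximation and the extension after restriction principle~\cite{EH1}, we may assume the following. The body $K$ is smooth, both bodies contain $0$ in their interior, and there are a compactly supported Hamiltonian isotopy $\varphi_s$, $s\in[0,1]$, and $\varepsilon>0$ with $\varphi_1((1+\varepsilon)K)\subset L$ and $(1+\varepsilon)T<T'$. Constants in this proof may depend on these data.

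\smallskip\noindent{\it Step 1: the Hamiltonians.} Let ${\cal L}$ be the set of actions of closed characteristics of $\partial K$ and their iterates. It has empty interior (see e.g.~\cite{Si}). Take $\tau\notin{\cal L}$, and a smooth convex function $\chi$ that vanishes on $[0,1]$ and has slope $\tau$ on $[1+\varepsilon,\infty)$. Put
$$H=\chi(g_K^2),\qquad H_s=H\circ\varphi_s^{-1},\qquad f_s(z)=A(z)-\int H_s(z).$$
We take $\tau>T'$ so large that $H_1\ge T(g_L^2-1)$. The critical values of $f_s$ do not depend on $s$. They are $0$ and the numbers $\chi^*(\sigma)=\max_{\rho\ge0}(\sigma\rho-\chi(\rho))$ with $\sigma\in{\cal L}\cap(0,\tau)$. On $(0,\tau)$ the function $\chi^*$ is strictly increasing, and $\sigma\le\chi^*(\sigma)\le(1+\varepsilon)\sigma$. Hence we can fix a number $b\in(T,T')$ that is not a critical value.

\smallskip\noindent{\it Step 2: a deformation.} Let $W_d$ be the space of trigonometric polynomials of degree at most $d$, with the $L^2$ norm, and let $\Pi_d$ be the projection onto it. On $W_d$ we have $\nabla f_s(z)=-i\dot z-\Pi_d\nabla H_s(z)$. We claim that there is $\kappa\in(0,b)$ such that, for all large $d$ and all $s$, one has $\|\nabla f_s\|\ge\kappa$ wherever $|f_s-b|\le\kappa$.

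Otherwise there are $z_j\in W_{d_j}$, $d_j\to\infty$, with $\nabla f_{s_j}(z_j)\to0$ and $f_{s_j}(z_j)\to b$. Then $\|\dot z_j\|\le C(1+\|z_j\|)$. If $\|z_j\|$ is unbounded, a subsequence of $z_j/\|z_j\|$ converges to a nonzero $1$-periodic orbit of $\tau g_K^2$, contrary to $\tau\notin{\cal L}$. If it is bounded, a subsequence converges to a critical point with value $b$. This proves the claim.

Let $\beta$ be a cutoff function, equal to $1$ near $b$ and supported in $(b-\kappa,b+\kappa)$. The time-dependent vector field $-\beta(f_s)\,\partial_sf_s\,\nabla f_s/\|\nabla f_s\|^2$ is bounded independently of $d$, and its flow preserves the moving level $\{f_s=b\}$. Flowing from $s=1$ to $s=0$ gives an equivariant map $\psi:W_d\to W_d$ with $\psi\{f_1\le b\}\subset\{f_0\le b\}$. It moves points by a distance bounded independently of $d$, and it fixes every point at which $f_s\le0$ for all $s$.

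\smallskip\noindent{\it Step 3: a family of loops.} Choose a compact invariant $Y\subset{\cal X}_T(L)$ of index at least $k$. Reparametrize $y\in Y$ using $\varrho=h_L(-i\dot y)+\varepsilon'$, and let $\tilde y$ be a Fej\'er mean of fixed high order of $y^\varrho$, with its constant term removed. The map $y\mapsto\tilde y$ is continuous and equivariant, and $h_L(-i\dot{\tilde y})\le\ell_L(y)+\varepsilon'$ pointwise. For small $\varepsilon'$ and high order we therefore have, uniformly on $Y$,
$$A(\tilde y)-\frac1{4T}\int h_L^2(-i\dot{\tilde y})\ge\kappa'>0 .$$
Let $W'\subset W_d$ be the span of the frequencies $-d,\dots,0$, so that $A\le0$ on $W'$. For $z=r\tilde y+u$ with $r\ge0$ and $u\in W'$, Fenchel's inequality gives
$$A(z)-\int Tg_L^2(z)\le A(z-r\tilde y)-r^2A(\tilde y)+\frac{r^2}{4T}\int h_L^2(-i\dot{\tilde y})\le-\kappa'r^2 .$$
Thus $f_1(z)\le T<b$, and $f_s(z)\le C-\kappa'r^2$ for all $s$. Consider the box $D=[0,R]\times\{u\in W':\|u\|\le R'\}$ and the map $\Sigma(y,r,u)=r\tilde y+u$ on $Y\times D$. Choose $R$ large and then $R'$ large, both independently of $d$. We can arrange that:
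\begin{itemize}
\item $f_s\le0$ on $\Sigma(Y\times\partial D)$ for all $s$ (for $r=0$ this holds because $H_s\ge0$);
\item $\int h_K(\nabla H(z))>2T'$ when $r=R$;
\item $f_0(r\tilde y+u)<f_0(r\tilde y)$ when $\|u\|=R'$.
\end{itemize}
For the second condition, note that $\|z\|_{L^1}$ dominates the positive Fourier coefficients of $R\tilde y$. For the last, use the quadratic growth of $H$.

\smallskip\noindent{\it Step 4: linking.} Let $\Pi'$ be the projection onto $W'$, and put
$$G(z)=\Bigl(\int h_K(\nabla H(z))-2T',\ -\Pi'\nabla f_0(z)\Bigr)\in\R\oplus W'.$$
On $Y\times\partial D$ we have $G\psi\Sigma=G\Sigma$, and the straight homotopy from this map to $(r-R/2,u)$ has no zeros there. Indeed, for $r=R$ both first coordinates are positive. For $\|u\|=R'$ both second coordinates pair positively with $u$, since $f_0$ is concave along $W'$. For $r=0$ the same is true unless $\nabla H(u)\equiv0$, and then both first coordinates are negative.

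Hence $G\psi\Sigma$ pulls the Thom class of $\R\oplus W'$ back to the Thom class $\Theta$ of $Y\times(D,\partial D)$. If $e^{k-1}$ vanished on an invariant neighborhood of the zero set of $G\psi\Sigma$, we would get $e^{k-1}\Theta=0$, contradicting the Thom isomorphism. So every such neighborhood has index at least $k$.

For $z\in W_d$, let $y(z)$ be the mean zero loop with $-i\dot y=\nabla H(z)-\int\nabla H(z)$. This is a continuous equivariant map. It remains to check that $y=y(z)$ lies in ${\cal X}_{T'}(K)$ when $z$ is in the image of $\psi\Sigma$ and $G(z)=0$. In that case $\int\nabla H(z)=0$ and $\ell_K(y)=2T'$, and $z-y$ has no frequencies in $[-d,-1]$. The norm $\|z\|$, and hence $\|\dot y\|$, is bounded independently of $d$. Therefore $A(z-y)\ge-C/d$. Since $H$ vanishes on $K$, its Legendre transform satisfies $H^*\ge h_K$, and
$$b\ge f_0(z)=A(z-y)-A(y)+\int H^*(-i\dot y)\ge 2T'-A(y)-C/d .$$
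For large $d$ this gives $A(y)>T'=\ell_K(y)^2/4T'$, as required.
\end{proof}

Upper bounds on the index will come from the following device. A \emph{multisection of order $R$} over an $S^1$-space $X$ is an equivariant local homeomorphism $\tilde X\to X$, with at most $R$ points in each fiber, together with a continuous invariant function $\theta:\tilde X\to(0,\infty)$, called the size. We require one further condition. For every $x\in X$ and $\varepsilon>0$, the points over $x$ extend to disjoint sections on a neighborhood of $x$, and these sections contain all points of size at least $\varepsilon$ over that neighborhood.

\begin{lemma}\label{lem-multi}
Suppose that $\F$ has characteristic $0$ or greater than $R$. If $e=0$ on a multisection $\tilde X$ of order $R$, then the image of $\tilde X$ in $X$ has index at most $R$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-multi}}]
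Let $\theta_1(x)\ge\theta_2(x)\ge\dots$ be the sizes of the points over $x$, followed by zeros. These functions are continuous, and the image of $\tilde X$ is the union of the open sets $U_r=\{\theta_r>\theta_{r+1}\}$, $1\le r\le R$. Over $U_r$, the $r$ largest points form an equivariant $r$-sheeted covering. Since $r$ is invertible in $\F$, the transfer shows that $e=0$ on $U_r$. Now use subadditivity.
\end{proof}

The next formula is that of Gutt and Hutchings~\cite{GH} when $\F=\Q$. For prime fields see~\cite{De}, and compare~\cite{Zh}.

\begin{proposition}\label{prop-toric}
If $\F$ has characteristic $0$ or greater than $k$, then
$$c_k^\F(X_\Omega)=\min\Bigl\{h_\Omega(v):v\in\Z_{\ge0}^n,\ \sum v_i=k\Bigr\}.$$
In particular, $c_k^\F$ is a $k$-normalized capacity.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-toric}}]
Write $X=X_\Omega$, and let the minimum $a$ be attained at $v$. Consider the loops whose $i$-th coordinate has frequencies in $\{1,\dots,v_i\}$. They form a complex representation of dimension $k$, whose unit sphere has index at least $k$. By Cauchy--Schwarz they satisfy
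$$\ell_X(y)^2\le\frac a\pi\sum_{v_i>0}\frac1{v_i}\int|\dot y_i|^2\le4aA(y).$$
Hence $c_k^\F(X)\le a$.

Conversely, let $T<b<a$ and $y\in{\cal X}_T(X)$. Rescale $y$ so that $\ell_X(y)=1$. Put $\varrho_i=|\dot y_i|+\varepsilon$ and $\ell_i=\int\varrho_i$, where $\varepsilon$ is so small that always $h:=h_X(\ell_1,\dots,\ell_n)\le\sqrt{b/T}$. The number $h$ is the maximum of the strictly concave function $\sum\ell_i\sqrt{I_i/\pi}$ over $I\in\Omega$. The maximizer has positive coordinates and depends continuously on $y$. The vector $\lambda_i=\ell_i/(h\sqrt{\pi I_i})$ is normal to $\Omega$ there, so
$$h_\Omega(\lambda)=1,\qquad\sum\ell_i^2/\lambda_i=\pi h^2 .$$
Give the pair $(i,q)$, $q\ge1$, the size $(b\lambda_i-q)_+|\widehat{y_i^{\varrho_i}}(q)|$. Since $h_\Omega(b\lambda)<a$, fewer than $k$ pairs satisfy $q<b\lambda_i$. If all sizes were zero, we would have $A(y)\le\sum\ell_i^2/(4\pi b\lambda_i)\le1/(4T)$, which is false.

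The pairs of positive size thus form a multisection of order $k-1$ with nonempty fibers. The phase of the Fourier coefficient maps it to $S^1$ with a locally constant weight $0<q<k$, so $e=0$ on it. By Lemma~\ref{lem-multi}, $\ind{\cal X}_T(X)<k$.
\end{proof}

\section{Proof of Theorems~\ref{thm-k} and~\ref{main-thm}}\label{sec-proof}

For unit vectors in a finite-dimensional Hermitian space, put
$$d(x,y)=\|xx^*-yy^*\|_{\rm HS}=\sqrt2\,{\rm dist}(x,\C y).$$
This is a Euclidean metric on projective space. For a set $P$ of unit vectors, $P^\eta$ denotes the set of unit vectors at $d$-distance less than $\eta$ from $P$. Given an integer $m\ge2$ and $0<\eta\le1$, we set
$$\delta=2^{-m},\qquad R=8m^22^m,\qquad r_1=\eta\delta^3/7,\qquad r_0=e^{-1/\delta}r_1 .$$
The first ingredient turns circle bundles into convex bodies.

\begin{proposition}\label{prop-bodies}
Let $P_1,\dots,P_N$ be compact $S^1$-invariant sets of unit vectors, each in its own Hermitian space. Suppose that they have $(r_0/100)$-nets with at most $M$ points in total, where $M\ge2$, and that $n\ge C2^m\log M$. Then there are circular convex bodies $K^J\subset\C^n$, $J\subset\{1,\dots,N\}$, with the following properties.

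\noindent {\rm (i)} $K^J$ decreases as $J$ grows, $B(1/2)\subset K^J\subset B(2^{m/2})$, and $K^J$ contains at least half of the volume of the latter ball.

\noindent {\rm (ii)} If $\ind_\F P_\nu\ge k$ for some $\nu\in J$, then $c_k^\F(K^J)\le16\pi$.

\noindent {\rm (iii)} If $\F$ has characteristic $0$ or greater than $R$, and $e=0$ on $P_\nu^\eta$ for all $\nu\in J$, then $c_k^\F(K^J)\ge2^m/(Cm^2)$ for all $k>R$.
\end{proposition}

We first describe the bodies. Place the sets $P_\nu$ in mutually orthogonal subspaces, let $x_i$ be the points of the nets, and write $d_{ij}=d(x_i,x_j)$. Let $\lambda$ be the probability measure $\delta\,dr/r$ on $[r_0,r_1]$, and put
$$\kappa_{ij}=\int e^{-d_{ij}^2/r^2}\,d\lambda(r).$$
Gaussian kernels are positive semidefinite, so $\kappa_{ij}=\langle\xi_i,\xi_j\rangle$ for some real unit vectors $\xi_i$. Set $u_i=x_i\otimes\xi_i$.

Since $n\ge C\delta^{-1}\log M$, there is a complex linear map $G$ into $\C^n$ such that
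\begin{equation}\label{rip}
|z|/2\le|Gz|\le2|z|\quad\text{on the span of any $1/\delta$ or fewer of the $u_i$.}
\end{equation}
Indeed, a normalized Gaussian matrix does this on one such span with probability at least $1-2e^{-n/C}$ (see e.g.~\cite{BDDW}), and there are at most $M^{1/\delta}$ spans to consider. Put $v_i=Gu_i$.

We apply Maurey's empirical method. A vector $z=\sum a_iu_i$ is the expectation of an average $Z$ of $1/\delta$ independent random vectors of the form $\|a\|_1\zeta u_i$, $|\zeta|=1$. Then ${\mathbb E}|Z|^2\le|z|^2+\delta\|a\|_1^2$, and~\eqref{rip} gives
\begin{equation}\label{maurey}
\Bigl|\sum a_iv_i\Bigr|^2\le4\Bigl|\sum a_iu_i\Bigr|^2+4\delta\|a\|_1^2 .
\end{equation}
Given $J$, let $I$ be the set of indices of the net points of the $P_\nu$, $\nu\in J$, and define
$$K^J=\{z\in\C^n:\ |z|\le\delta^{-1/2},\ \ |\langle z,v_i\rangle|\le1\text{ for all }i\in I\}.$$
By duality,
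\begin{equation}\label{support}
h_{K^J}(w)=\min\Bigl\{\|a\|_1+\delta^{-1/2}|b|\ :\ w=\sum_{i\in I}a_iv_i+b\Bigr\}.
\end{equation}

Part (iii) requires two lemmas. The first says that, relative to any distribution of mass, the kernel $\kappa$ is close to the kernel of a tree, and that this tree varies continuously. For $\ell\in[0,\infty)^I$ and $D\subset I$, write $\ell(D)=\sum_{i\in D}\ell_i$.

\begin{lemma}\label{lem-tree}
There are numbers $\tau(D)\ge0$, for $\emptyset\ne D\subset I$, depending continuously on $\ell$ in the simplex $\ell(I)\le1$, with the following properties. The sets with $\tau(D)>0$, which we call clusters, are pairwise nested or disjoint, and have diameter at most $6r_1/\delta$. For each $i$ one has $\sum_{D\ni i}\tau(D)\le1$. Finally, if $|a_i|\le\ell_i$ for all $i$, then
$$\Bigl|\sum a_iu_i\Bigr|^2\le\sum_D\tau(D)\Bigl|\sum_{i\in D}a_ix_i\Bigr|^2+Cm\delta\|a\|_1 .$$
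\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-tree}}]
Let $\psi(t)=\min\{1,(2-t)_+\}$, and let $\rho_i$ be the infimum of the $r>0$ for which
$$\delta r+\sum_j\ell_j\,\psi(d_{ij}/r)\ge2\delta .$$
The left side is continuous, and strictly increasing in $r$. So $\rho_i$ is continuous in $\ell$, and
\begin{equation}\label{masses}
\ell\{j:d_{ij}<\rho_i\}\le2\delta,\qquad\ell\{j:d_{ij}<2r\}\ge\delta\quad\text{if }\rho_i\le r\le1,\ r>0 .
\end{equation}
Let $\hat d_{ij}$ be the least $r$ for which $i$ and $j$ are joined by a chain of indices $s$ with $\rho_s\le r$ and with steps of length at most $r$. In particular $\hat d_{ii}=\rho_i$. These numbers are continuous in $\ell$.

We claim that $\hat d_{ij}\le r\le1$, $r>0$, implies $d_{ij}\le6r/\delta$. For each integer $0\le t\le d_{ij}/6r$, the chain contains a point whose distance from $x_i$ lies in $[6tr,6tr+r]$. The balls of radius $2r$ about these points are disjoint, and by~\eqref{masses} each has mass at least $\delta$. The claim follows.

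For each $r$, the relation $\hat d_{ij}\le r$ partitions the set $\{i:\rho_i\le r\}$. A set $D$ is one of the classes exactly when
$$\max_{i,j\in D}\hat d_{ij}\le r<\min_{i\in D,\,j\notin D}\hat d_{ij}.$$
Let $\tau(D)$ be the $\lambda$-measure of the set of such $r$. All the stated properties except the last are now clear. Moreover, $\hat\kappa_{ij}:=\sum_{D\ni i,j}\tau(D)=\lambda\{r\ge\hat d_{ij}\}$.

Suppose that $d_{ij}\ge\max\{\rho_i,\rho_j\}$. Then $\hat d_{ij}\le d_{ij}$, and the claim shows that $\hat\kappa_{ij}$ is within $\delta\log(6/\delta)$ of $\lambda\{r\ge d_{ij}\}$. The latter is within $C\delta$ of $\kappa_{ij}$, because $\int_0^\infty|e^{-1/r^2}-{\bf 1}_{r\ge1}|\,dr/r$ is finite. Thus $|\kappa_{ij}-\hat\kappa_{ij}|\le Cm\delta$ for such pairs. Over the remaining pairs, $\sum|a_i||a_j|\le4\delta\|a\|_1$ by~\eqref{masses}. Since $\|a\|_1\le1$, replacing $\kappa$ by $\hat\kappa$ in
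$$\Bigl|\sum a_iu_i\Bigr|^2=\sum_{i,j}a_i\bar a_j\langle x_i,x_j\rangle\kappa_{ij}$$
gives the inequality.
\end{proof}

Let ${\cal Z}$ be the space of tuples $\gamma=(\gamma_i)_{i\in I}$ of mean zero loops in $W^{1,1}(S^1,\C)$ whose lengths $\ell_i$ satisfy $\ell(I)\le1$. Each $\gamma\in{\cal Z}$ has its clusters, which do not change under time shifts. For $f\in\R^I$ put $\gamma_f=\sum f_i\gamma_ix_i$. This loop has length at most $\|f\|:=\sum|f_i|\ell_i$.

\begin{lemma}\label{lem-index}
Under the hypotheses of Proposition~\ref{prop-bodies}{\rm (iii)}, there is an invariant set ${\cal U}\subset{\cal Z}$ of index at most $R$ with the following property. If $\gamma\notin{\cal U}$, then for every cluster $D$ the loop $\gamma_{{\bf 1}_D}$ has diameter at most $Cm\delta$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-index}}]
The plan is to write each indicator ${\bf 1}_D$ as a sum of at most $m$ blocks, taken from a short list that varies continuously. The Fourier coefficients of the blocks will form a multisection.

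\smallskip\noindent{\it Branches.} For integers $2\le l\le m$ and $3\le j\le2^l$, put $\chi_{l,j}(D)=(1-|2^l\ell(D)-j|)_+$. A cluster has \emph{type} $(l,j)$ if $\chi_{l,j}(D)>0$; it may have several types. Its mass then lies strictly between $(j-1)2^{-l}$ and $(j+1)2^{-l}$. As $2(j-1)\ge j+1$, it cannot contain two disjoint clusters of the same type. Hence intersection is an equivalence relation on the clusters of a given type. We call its classes \emph{branches} of level $l$.

Each branch is totally ordered by inclusion. There are at most $2^l/(j-1)$ branches of type $(l,j)$, and so at most $l2^l$ of level $l$. For a branch $\alpha$ of type $(l,j)$ define
$$t_\alpha=\sum_{D\in\alpha}\tau(D)\chi_{l,j}(D),\qquad f_\alpha=\frac1{t_\alpha}\sum_{D\in\alpha}\tau(D)\chi_{l,j}(D)\,{\bf 1}_D .$$
Then $\|f_\alpha-{\bf 1}_D\|\le2\cdot2^{-l}$ for every $D\in\alpha$.

\smallskip\noindent{\it Blocks.} A \emph{block} of level $l$ is an object of one of the following two kinds. It comes with a vector $f$ and a number $t>0$.
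\begin{itemize}
\item A branch $\alpha$ of type $(l,j)$ with $j\le5$. Here $f=f_\alpha$ and $t=t_\alpha$.
\item A pair of branches $\alpha,\alpha'$, of types $(l,j)$ and $(l-1,j')$, with a common member. Here $f=f_\alpha-f_{\alpha'}$ and $t=\sum_{D\in\alpha\cap\alpha'}\tau(D)\chi_{l,j}(D)\chi_{l-1,j'}(D)$.
\end{itemize}
In both cases $\|f\|\le6\cdot2^{-l}$, and $f$ is supported in a single cluster. Given $\alpha$, there are at most three values of $j'$, and each determines $\alpha'$. So there are at most $4l2^l$ blocks of level $l$.

Let $D$ be a cluster with $\ell(D)\ge3\delta$, and let $l_0$ be the least integer with $\ell(D)\ge3\cdot2^{-l_0}$. For $l_0\le l\le m$, the cluster $D$ belongs to a branch $\alpha_l$ of type $(l,\lfloor2^l\ell(D)\rfloor)$, and
\begin{equation}\label{telescope}
{\bf 1}_D=f_{\alpha_{l_0}}+\sum_{l_0<l\le m}(f_{\alpha_l}-f_{\alpha_{l-1}})+({\bf 1}_D-f_{\alpha_m}).
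\end{equation}
The last term has norm at most $2\delta$, and all the other terms are vectors of blocks.

\smallskip\noindent{\it The multisection.} For a block of level $l$ put $\varrho=|\dot\gamma_f|+2^{-l}$. For $0<|q|\le2^{m-l}$, let $w\,(=w_q)$ be the $q$-th Fourier coefficient of $\gamma_f^\varrho$. Give the pair (block, $q$) the size $\theta=t\,(|w|-\delta^2)_+$. The number of such pairs is at most $\sum_l8l2^m\le R$. Let $\tilde{\cal Z}$ consist of the tuples $\gamma$ together with a pair of positive size, and let ${\cal U}$ be its image in ${\cal Z}$.

We check that $\tilde{\cal Z}$ is a multisection. A block is specified by its one or two types, and by any one cluster $D$ in it that has these types. Two such clusters specify the same block if and only if they intersect. For a fixed set $D$, being a cluster of given types is an open condition on $\gamma$. Fixing the types, $D$ and $q$ therefore defines a local section. Two such sections either agree or are disjoint on their common domain, and we use them to topologize $\tilde{\cal Z}$.

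Along a section, the sums defining $t$ and $f$ may be taken over all subsets of $I$ that meet $D$, since the additional terms vanish. Hence $t$, $f$, $w$ and $\theta$ are continuous. Now let $\gamma\to\gamma^0$. If a block of $\gamma$ does not continue a block of $\gamma^0$, then every term in its $t$ vanishes at $\gamma^0$. Since $|w|\le1$, the sizes of all pairs that do not continue a point of $\tilde{\cal Z}$ over $\gamma^0$ tend to zero. So $\tilde{\cal Z}$ is a multisection of order $R$.

At a point of $\tilde{\cal Z}$ we have $|w|>\delta^2$ and $w=\sum c_ix_i$, where $\sum|c_i|\le\|f\|/2\pi\le1$ and $i$ runs over one cluster. This cluster has diameter at most $6r_1/\delta$, so it lies in a single $P_\nu$. For any $i$ in it,
$$d(w/|w|,x_i)\le6r_1/\delta^3<\eta .$$
Thus $w/|w|$ maps $\tilde{\cal Z}$ to the disjoint union of the sets $P_\nu^\eta$, $\nu\in J$, with the locally constant weight $q$. Since $0<|q|\le R$, it follows that $e=0$ on $\tilde{\cal Z}$. Lemma~\ref{lem-multi} gives $\ind{\cal U}\le R$.

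\smallskip\noindent{\it The diameter bound.} Let $\gamma\notin{\cal U}$, and consider a block of level $l$. The loop $\gamma_f^\varrho$ has speed at most $7\cdot2^{-l}$. By Jackson's theorem, it is uniformly within $C2^{-l}/2^{m-l}=C\delta$ of its convolution with a nonnegative trigonometric polynomial of mean one and degree at most $2^{m-l}$. All the coefficients $w_q$ have norm at most $\delta^2$, so this convolution is within $2\delta$ of a constant. Hence $\gamma_f$ has diameter at most $C\delta$. The lemma now follows from~\eqref{telescope}; it is trivial for clusters with $\ell(D)<3\delta$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-bodies}}]
Write $K=K^J$.

(i) The inclusions follow from $|v_i|\le2$. A uniformly distributed point of $B(\delta^{-1/2})$ violates a given constraint with probability at most $(1-\delta/4)^n\le1/(2M)$. This gives the volume bound.

(ii) Choose an invariant partition of unity $\theta_i$ on $P_\nu$, with $\theta_i(x)>0$ only if $d(x,x_i)<r_0/50$. Define the equivariant map
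$$v(x)=\sum\theta_i(x)\langle x,x_i\rangle v_i .$$
By~\eqref{support}, $h_K(v(x))\le1$. If $\theta_i(x)$ and $\theta_j(x)$ are positive, then $1-\kappa_{ij}\le d_{ij}^2/r_0^2\le1/625$. Consequently
$$|\langle x,x_i\rangle u_i-\langle x,x_j\rangle u_j|\le2r_0/50+\sqrt2/25<1/10 .$$
Together with~\eqref{rip}, this gives $|v(x)|\ge0.49-0.2>1/4$. The loop $e^{2\pi it}v(x)$ has $\ell_K\le2\pi$ and $A>\pi/16$. So $P_\nu$ maps equivariantly to ${\cal X}_{16\pi}(K)$.

(iii) By~\eqref{support} and a partition of unity on the sphere, there are continuous, positively homogeneous maps $a(w)$ and $b(w)$ with
$$w=\sum a_i(w)v_i+b(w),\qquad\|a(w)\|_1+\delta^{-1/2}|b(w)|\le2h_K(w).$$
For a nonconstant mean zero loop $y$, apply them to $\dot y/4\ell_K(y)$, subtract the means, and integrate. This gives mean zero loops $\gamma_i$ and $\beta$ with
$$\Gamma:=\frac{y}{4\ell_K(y)}=\sum\gamma_iv_i+\beta,\qquad\sum\int|\dot\gamma_i|+\delta^{-1/2}\int|\dot\beta|\le1 .$$
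The map $y\mapsto\gamma\in{\cal Z}$ is continuous and equivariant.

Suppose that $\gamma\notin{\cal U}$, and let $a=\gamma(t)-\gamma(s)$ be any chord. Then $|a_i|\le\ell_i$. For every cluster $D$, the vector $\sum_{i\in D}a_ix_i$ has norm at most $Cm\delta$ by Lemma~\ref{lem-index}, and also at most $\sum_{i\in D}|a_i|$. Lemma~\ref{lem-tree} and~\eqref{maurey} yield
$$\Bigl|\sum a_iv_i\Bigr|^2\le Cm\delta\|a\|_1 .$$
Reparametrize all the loops simultaneously so that $\sum|\dot\gamma_i|+\delta^{-1/2}|\dot\beta|\le2$. This does not change $A(\Gamma)$. For $0<h\le1$ we obtain $|\Gamma(t+h)-\Gamma(t)|^2\le C\min\{h^2,m\delta h\}$, and hence
$$A(\Gamma)\le\pi\sum_q|q||\hat\Gamma(q)|^2\le C\int_0^1\!\!\int_0^1|\Gamma(t+h)-\Gamma(t)|^2\,dt\,\frac{dh}{h^2}\le Cm^2\delta .$$
Thus $y\notin{\cal X}_T(K)$ for $T=2^m/(Cm^2)$. In other words, $y\mapsto\gamma$ maps ${\cal X}_T(K)$ into ${\cal U}$, and $\ind{\cal X}_T(K)\le R$.
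\end{proof}

The second ingredient is a supply of circle bundles with small nets. To obtain the sharp count in Corollary~\ref{cor}, it matters that the nets depend on $p$ only through $\log p$.

\begin{proposition}\label{prop-bundles}
Let $p>k\ge2$ be a prime and $\eta=1/(200k)$.

\noindent {\rm (i)} There is a compact invariant set $P$ of unit vectors with $\ind_{\F_p}P\ge k$, such that $e=0$ on $P^\eta$ over every field of characteristic other than $p$. For $0<r<1$ it has an $r$-net with at most $(Ck^2r^{-2}\log p)^k$ points.

\noindent {\rm (ii)} If $p\le2k$, there is a compact invariant set $P$ of unit vectors with $\ind_\Q P\ge k$, such that $e=0$ on $P^\eta$ over $\F_p$. For $0<r<1$ it has an $r$-net with at most $(Ck/r)^{2k}$ points.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-bundles}}]
For an invariant set of unit vectors, $e$ is, up to sign, the first Chern class of the tautological line bundle on its projectivization.

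We begin with an observation on tensors. Let $w$ be a unit vector with $d(w,x_1\otimes\dots\otimes x_s)<\eta$, where $s\le2k$. The partial trace $\rho_i$ of $ww^*$ on the $i$-th factor satisfies $\langle\rho_ix_i,x_i\rangle>1-\eta^2/2$. Its top eigenline $\C z_i$ is therefore simple, depends continuously on $w$, and satisfies $d(z_i,x_i)<2\eta$. Since $d$ is subadditive under tensor products, $w$ is not orthogonal to $z_1\otimes\dots\otimes z_s$. Hence the line $\C w$ is continuously isomorphic to $\C z_1\otimes\dots\otimes\C z_s$.

(ii) Take $P=\{x^{\otimes p}:x\in\C^k,\ |x|=1\}$. Its projectivization is $\C P^{k-1}$, and $e$ is $p$ times a generator. So $\ind_\Q P=k$. On $P^\eta$ the lines $\C z_i$ are pairwise non-orthogonal, and hence isomorphic. Thus the Chern class is divisible by $p$. The net is the image of an $(r/Cp)$-net in the sphere.

(i) Write $p$ in binary: $p_0=1$, $p_{i+1}=2p_i+\epsilon_i$ with $\epsilon_i\in\{0,1\}$, and $p_t=p$. Then
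$$\Z/p=\langle\, s_0,\dots,s_t\ |\ s_{i+1}=s_i^2s_0^{\epsilon_i},\ s_t=1\,\rangle .$$
Triangulating the presentation complex gives a two-dimensional simplicial complex $Y$ with at most $C\log p$ simplices and $\pi_1(Y)=\Z/p$. Let $g_{ab}$ be a simplicial cocycle, with values in the $p$-th roots of unity, that represents a faithful character. Let $V$ be the vertex set, and let $Q$ consist of the unit vectors $x\in\C^V$ that are supported on a simplex and satisfy $x_a\bar x_b\in g_{ab}\cdot[0,\infty)$ on each edge.

Then $Q\to Q/S^1=Y$ is the flat circle bundle defined by $g$. Its Chern class is annihilated by $p$. This class is nonzero modulo $p$, because it comes from a generator of $H^2(B\Z/p;\F_p)$, and $B\Z/p$ is obtained from $Y$ by attaching cells of dimension at least three.

There is an equivariant map $Q^{1/100}\to Q$. Indeed, let $w$ be a unit vector with $|w-x|<1/100$ for some $x\in Q$. The vector $t_a=(|w_a|-1/10)_+$ is nonzero and is supported on a face of the support of $x$. On that face, the phases of $w$ and $x$ differ by less than $\pi/2$. So there is a unique $x'\in Q$ with $|x'_a|=t_a/|t|$ and $\langle w,x'\rangle>0$, and it depends continuously on $w$.

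Now take $P=\{x_1\otimes\dots\otimes x_k:x_i\in Q\}$. Its projectivization is $Y^k$, and $e=e_1+\dots+e_k$. Since $p>k$, the class $e^k=k!\,e_1\cdots e_k$ is nonzero over $\F_p$. On $P^\eta$ each $z_i$ lies in $Q^{1/100}$, so the Chern class is annihilated by $p$. Finally, $Q$ has an $(r/k)$-net with at most $C(k/r)^2\log p$ points, and the tensor products of these points form the required net.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main-thm}}]
Let $m\ge2$ be the least integer for which the lower bound in Proposition~\ref{prop-bodies}(iii) exceeds $16\pi\Lambda$. Then $m\le C\log\Lambda$ and $2^m\le C\Lambda\log^2\Lambda$. Put $k=R+1$ and $\eta=1/(200k)$. Let $p_1<\dots<p_N$ be the first $N$ primes greater than $k$, and let $P_\nu$ be given by Proposition~\ref{prop-bundles}(i) for $p_\nu$.

We have $\log(1/r_0)\le C2^m$ and $p_N\le(N+k)^2$. Since $k\log\log p_N\le k\log k+\log p_N$, the total size $M$ of the nets satisfies
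$$2^m\log M\le C2^m(\log N+k2^m)\le C\Lambda\log^2\Lambda\,\log N+C\Lambda^3\log^8\Lambda .$$
If the constant in the statement of the theorem is large enough, Proposition~\ref{prop-bodies} applies. Set $K_S=2K^J$, where $J$ is the complement of $S$. The inclusions and the volume bound follow from part (i) of that proposition.

If $\nu\in S\setminus S'$, then parts (ii) and (iii), applied over $\F=\F_{p_\nu}$, give
$$c_k^\F(K_S)>64\pi\Lambda\ge c_k^\F(\sqrt\Lambda K_{S'}).$$
By Proposition~\ref{prop-mono}, $K_S\not\emb\sqrt\Lambda K_{S'}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-k}}]
For bounded $k$ the ball will do. Otherwise, let $m$ be the largest integer with $8m^22^m<k$, so that $2^m/m^2\ge k/(C\log^4k)$. Choose a prime $k<p\le2k$. Both sets in Proposition~\ref{prop-bundles} have $(r_0/100)$-nets with $\log M\le Ck^2$. So Proposition~\ref{prop-bodies} applies to each of them, with $N=1$, when $n\ge Ck^3$. The set in (ii) gives a body $K$, and the set in (i) a body $K'$, with
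$$c_k(K),\ c_k^{\F_p}(K')\le16\pi,\qquad c_k^{\F_p}(K),\ c_k(K')\ge\frac k{C\log^4k}.$$
By Propositions~\ref{prop-mono} and~\ref{prop-toric}, $\underline c_k\le c_k^{\F_p}\le\overline c_k$, and the theorem follows.
\end{proof}

\section{Symplectic Distances between Convex Bodies}

For the upper bound in Corollary~\ref{cor} we use the following consequence of Barvinok's theorem~\cite[Theorem 1.1]{Ba}. If $\tau>1$ and $\tau^j\ge6\binom{d+j}j^{1/2}$, then every centrally symmetric convex body $K\subset\R^d$ satisfies $P\subset K\subset\tau P$ for some polytope $P$ with at most $8\binom{d+j}j$ vertices.

\begin{proof}[{\bf Proof of Corollary~\ref{cor}}]
(i) In the proof of Theorem~\ref{main-thm}, take $K=K^{\{1\}}$. Then $c_k^{\F_{p_1}}(K)\le16\pi$, while $c_k^\Q(K)>16\pi\Lambda$. By Proposition~\ref{prop-toric}, these two capacities take the same value $a$ on a convex toric domain $X$. If $X\emb K\emb\sqrt\Lambda X$, then $a\le16\pi$ and $\Lambda a>16\pi\Lambda$, a contradiction.

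(ii) The bodies $K_S$ with $|S|=\lfloor N/2\rfloor$ are pairwise $\Lambda$-incomparable. This gives the lower bound.

For the upper bound, apply Barvinok's theorem with $d=2n$, $\tau=\sqrt\Lambda/3$ and $j=\lceil Cn/\Lambda\rceil$. Each symmetric body $B(1)\subset K\subset B(n)$ satisfies $P\subset K\subset\tau P$, where $P$ has at most $V=\exp(Cn\log\Lambda/\Lambda)$ vertices. Move these vertices to a fixed $(1/2\tau)$-net of $B(n)$. As $P\supset B(1/\tau)$, the resulting polytope $P'$ satisfies $P'\subset\frac32K$ and $K\subset2\tau P'$. If two bodies $K$ and $L$ give the same $P'$, then $K\subset\sqrt\Lambda L$. The number of possible $P'$ is at most $(Cn^2)^{2nV}\le\exp(V^2)$.

(iii) This is the usual argument for the order dimension of a Boolean lattice. Let $\bar\nu$ denote the complement of $\{\nu\}$. Since $K_{\{\nu\}}\not\emb\sqrt\Lambda K_{\bar\nu}$, some member $c$ of the family has $c(K_{\{\nu\}})>c(K_{\bar\nu})$. One capacity cannot serve two indices $\mu\ne\nu$, for then
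$$c(K_{\{\nu\}})>c(K_{\bar\nu})\ge c(K_{\{\mu\}})>c(K_{\bar\mu})\ge c(K_{\{\nu\}}).$$
So the family has at least $N$ members.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABE} Abbondandolo, A., Benedetti, G., Edtmair, O. {\it Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, arXiv:2312.07363.

\bibitem{BC} Bahri, A., Coron, J.-M. {\it On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41, 253--294 (1988).

\bibitem{BDDW} Baraniuk, R., Davenport, M., DeVore, R., Wakin, M. {\it A simple proof of the restricted isometry property for random matrices}, Constr. Approx. 28, 253--263 (2008).

\bibitem{Ba} Barvinok, A. {\it Thrifty approximations of convex bodies by polytopes}, Int. Math. Res. Not. (2014), arXiv:1206.3993.

\bibitem{CD} Chaudhuri, K., Dasgupta, S. {\it Rates of convergence for the cluster tree}, Advances in Neural Information Processing Systems 23 (2010).

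\bibitem{CGG} \c{C}ineli, E., Ginzburg, V. L., G\"urel, B. Z. {\it Filtered symplectic homology and closed Reeb orbits}, arXiv:2606.13372.

\bibitem{De} Deutsch, A. {\it Torsion phenomena in symplectic capacities via Clarke duality}, arXiv:2611.20238.

\bibitem{DM} Djadli, Z., Malchiodi, A. {\it Existence of conformal metrics with constant $Q$-curvature}, Ann. of Math. 168, 813--858 (2008).

\bibitem{EH0} Ekeland, I., Hofer, H. {\it Convex Hamiltonian energy surfaces and their periodic trajectories}, Comm. Math. Phys. 113, 419--469 (1987).

\bibitem{EH1} Ekeland, I., Hofer, H. {\it Symplectic topology and Hamiltonian dynamics}, Math. Z. 200, 355--378 (1989).

\bibitem{EH2} Ekeland, I., Hofer, H. {\it Symplectic topology and Hamiltonian dynamics II}, Math. Z. 203, 553--567 (1990).

\bibitem{FR} Fadell, E., Rabinowitz, P. {\it Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems}, Invent. Math. 45, 139--174 (1978).

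\bibitem{Gl} Gluskin, E. D. {\it The diameter of the Minkowski compactum is roughly equal to $n$}, Funct. Anal. Appl. 15 (1981).

\bibitem{GO} Gluskin, E. D., Ostrover, Y. {\it Asymptotic equivalence of symplectic capacities}, Comment. Math. Helv. 91 (2016), arXiv:1509.01797.

\bibitem{Gu} Guth, L. {\it Symplectic embeddings of polydisks}, Invent. Math. 172, 477--489 (2008).

\bibitem{GH} Gutt, J., Hutchings, M. {\it Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18, 3537--3600 (2018).

\bibitem{GR1} Gutt, J., Ramos, V. G. B. {\it Characterizing symplectic capacities on ellipsoids}, arXiv:2312.06476.

\bibitem{GR2} Gutt, J., Ramos, V. G. B. {\it The equivalence of Ekeland--Hofer and equivariant symplectic homology capacities}, arXiv:2412.09555.

\bibitem{HKO} Haim-Kislev, P., Ostrover, Y. {\it A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

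\bibitem{HiZ} Hind, R., Zhang, J. {\it The shape invariant and Banach--Mazur geometry}, arXiv:2611.40449.

\bibitem{Mat} Matijevi\'c, S. {\it Positive ($S^1$-equivariant) symplectic homology of convex domains, higher capacities, and Clarke's duality}, arXiv:2410.13673.

\bibitem{OA} OpenAI. {\it Symplectic balls in symmetric polar products}, preprint (2026), github.com/openai/math.

\bibitem{Pi} Pisier, G. {\it On the metric entropy of the Banach--Mazur compactum}, Mathematika 61 (2015), arXiv:1306.5325.

\bibitem{Si} Sikorav, J.-C. {\it Syst\`emes hamiltoniens et topologie symplectique}, Dipartimento di Matematica dell'Universit\`a di Pisa (1990).

\bibitem{TZ} Tang, X., Zhang, C. {\it Symmetric Lagrangian products and the Viterbo conjecture}, arXiv:2612.18952.

\bibitem{Zh} Zhang, B. {\it Capacities from the Chiu--Tamarkin complex}, arXiv:2103.05143.

\end{thebibliography}
\end{document}
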